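# Stochastic differential equations driven by fractional Lévy processes: well-posedness up to the scaling threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stochastic differential equations with an irregular drift and the additive noise $Z_t=\int_0^t(t-s)^\kappa\,dL_s$, where $\kappa\ge0$ and $L$ is any Lévy process whose symbol has order $\alpha\in(0,2]$. With $H=\kappa+1/\alpha$, we prove weak existence and uniqueness in law, in every dimension, for $\beta$-Hölder drifts with $\beta>1-1/H$. This threshold cannot be lowered. When $H<1$, the result covers all bounded measurable drifts, all subcritical $L^q_tL^p_x$ drifts, and distributional drifts of regularity above $\frac12-\frac1{2H}$. In dimension one the solution is strong and pathwise unique. The noise is in general neither Markovian nor Gaussian, and no Girsanov transform is available. We replace it by a gradient estimate on path space, derived from Marchaud's formula.

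**Keywords:** fractional Lévy process; Krylov estimate; linear fractional stable motion; Marchaud derivative; regularization by noise; uniqueness in law.

## 1. Introduction

This paper concerns the stochastic differential equation (SDE) in $\mathbb R^d$

$$X_t=x+\int_0^tb(s,X_s)\,ds+Z_t,\qquad Z_t=\int_0^t(t-s)^\kappa\,dL_s. \tag{1.1}$$

Here $\kappa\ge0$, and $L$ is a Lévy process whose symbol has real part of order $|\xi|^\alpha$ at infinity. The scaling index of $Z$ is

$$H=\kappa+1/\alpha\in[1/2,\infty).$$

For Brownian $L$, the noise is a fractional Brownian motion (fBM) in Riemann–Liouville form. For stable $L$, it is a linear fractional stable motion.

One motivation comes from insurance. Bai and Ma [2] model a reserve by an SDE driven by an fBM and an independent Poisson point process, so that the memory lies in the Gaussian part alone. Suppose instead that the claims themselves have a lasting effect, a claim of size $z$ at time $s$ costing $z(t-s)^\kappa$ by time $t$. This gives a shot noise as in [15], and heavy-tailed claims lead after rescaling to (1.1) with stable $L$. A premium that changes at a given reserve level makes $b$ discontinuous.

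Our purpose is to answer, for (1.1), the question raised in [2]: how little can be assumed about $b$? Scaling suggests an answer. In time $r$ the noise fluctuates by $r^H$, and this changes the integral of a $\beta$-Hölder drift by $r^{1+\beta H}$. The noise therefore dominates exactly when

$$\beta>1-1/H. \tag{1.2}$$

Uniqueness in law under (1.2) is known for Brownian and stable-type $L$ when $\kappa$ is an integer. Then (1.1) is a finite-dimensional Markov system and PDE methods apply. See [16, 23] for $\kappa=0$, [7, 19] for $\kappa\ge1$, and [1] for distributional drifts with $\kappa=0$.

For fBM, strong well-posedness holds when $\beta>1-1/(2H)$ [6, 10, 21], and this exponent also appears in [2]. Weak existence for certain discontinuous drifts goes back to [20]. Galeati and Gerencsér [10] point out that weak well-posedness in a whole subcritical regime was available only in the Markov cases. Butkovsky and Mytnik [5] then proved uniqueness in law for $H\le1/2$ and $\beta>\frac12-\frac1{2H}$. For $H>1/2$, the best results we know are those of Butkovsky, Ling and Lucertini [4], for bounded drifts with $H<(1+\sqrt5)/4$, and of Lagelouze [17], for $\beta>1-\frac3{4H}$ with $H<3/4$. These three papers rest on Girsanov's theorem.

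Much less is known for noises with both memory and jumps. The pathwise method of Harang and Ling [12] goes below the Lipschitz class only for small $H$. For non-integer $\kappa>0$ and pure-jump $L$, we know of no earlier uniqueness theorem for Hölder or bounded drifts.

We show that (1.2) is the right condition for every $\kappa\ge0$ and $\alpha\in(0,2]$. No symmetry, moment or density assumption is made on the Lévy measure. Equation (1.1) has a weak solution, unique in law (Theorems 4.1 and 6.1), for each of the following drifts.

| Drift | Condition |
|---|---|
| $L^q$ in time, $\beta$-Hölder or bounded ($\beta=0$) in space | $1/q+H(1-\beta)<1$ |
| $L^q$ in time, $L^p$ in space | $1/q+H(1+d/p)<1$ |
| bounded in time, a distribution of regularity $\beta<0$ | $\beta>\frac12-\frac1{2H}$ |

In the third case, solutions are taken in a regularity class as in [5]. In the first two, the law is Lipschitz in the initial value and in the drift (Theorem 6.2). For $d=1$ the solution is strong and pathwise unique in all three cases (Theorems 6.3 and 7.1). The first condition is sharp up to the case of equality (Theorem 8.1). For Brownian $L$, the results remove the restrictions of [4, 17] in the range $H>1/2$.

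The main difficulty is that both usual tools fail. There is no finite-dimensional Kolmogorov equation. Moreover, a pure-jump Lévy path is determined by its jumps, so a change of measure cannot absorb a drift.

We work instead with the value function on path space, as in [24]. A jump at time $s$ moves the path in the direction $(\cdot-s)_+^\kappa$, whereas the drift moves it in the direction $\mathbf 1_{[s,1]}$. We first show that the value function has more than $\alpha H$ derivatives in the former direction. For this we freeze the drift and take differences of high order, a device used for densities in [8, 9]. We then transfer the regularity to the latter direction by Marchaud's formula, which plays the role of the brackets in Hörmander's argument [14].

Section 2 collects facts on fractional calculus and on the noise, and Section 3 formulates the problem. Weak solutions are constructed in Section 4. Section 5 proves the gradient estimate, which is the core of the paper. Uniqueness is treated in Section 6, strong solutions in Section 7, and sharpness in Section 8.

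## 2. Preliminaries

By a linear change of time we work on $[0,1]$. Constants $C,c>0$ may change from line to line. We write $q'$ for the exponent conjugate to $q$, $\|\cdot\|_2$ for the norm of $L^2(\Omega)$, $\mathbb E_s=\mathbb E[\,\cdot\,|\mathcal F_s]$, and $\Delta_xf=f(\cdot+x)-f$. For $\beta<0$, $\mathcal C^\beta$ is the Besov space $B^\beta_{\infty,\infty}$.

### 2.1. Fractional calculus

Let $k(u)=u^\kappa\mathbf 1_{\{u\ge0\}}$, with $0^0=1$, and let $k_s=k(\cdot-s)$. For an integer $m>\kappa+1$ and $\tau>0$, put

$$\psi_{s,\tau}=\sum_{j=0}^m(-1)^j\binom mj k_{s+j\tau}. \tag{2.1}$$

This function vanishes before $s$. For $v\ge s$,

$$|\psi_{s,\tau}(v)|\le2^m(v-s)^\kappa,\qquad |\psi^{(i)}_{s,\tau}(v)|\le C\tau^m(v-s)^{\kappa-m-i}\ \text{ if }v-s\ge2m\tau,\ i=0,1. \tag{2.2}$$

The first lemma is Marchaud's formula [22] applied to $k$.

**Lemma 2.1.** *If $\kappa>0$, there is $c_0>0$ such that*

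$$c_0\mathbf 1_{[s,1]}=\int_0^\infty\tau^{-1-\kappa}\psi_{s,\tau}\,d\tau,$$

*with absolute convergence in $L^a([0,1])$ for every $a\in[1,\infty)$.*

**Proof.** By (2.2), $\|\psi_{s,\tau}\|_{L^a}\le C\min(1,\tau^{\kappa+1/a})$, which gives the convergence. The substitution $\tau=(v-s)\tau'$ shows that the integral at $v>s$ equals a constant $c_0$. The same is true with $|\psi_{s,\tau}|$ in place of $\psi_{s,\tau}$. Integrating against $e^{-(v-s)}dv$ over $(s,\infty)$ gives

$$c_0=\Gamma(\kappa+1)\int_0^\infty\tau^{-1-\kappa}(1-e^{-\tau})^m\,d\tau>0.\qquad\square$$

**Lemma 2.2.** *Let $\gamma>1$ and $N\in\mathbb N$. Let $\phi:\mathbb R\to\mathbb R$ be bounded and continuous, with $\|\Delta_x^N\phi\|_\infty\le A|x|^\gamma$ for all $x$. Then, for every $a>0$,*

$$\operatorname{Lip}\phi\le C_{N,\gamma}\Big(a^{-1}\sup_{|x|\le a}\|\Delta_x\phi\|_\infty+Aa^{\gamma-1}\Big).$$

**Proof.** In this proof, $f_a=a^{-1}f(\cdot/a)$. Take a smooth probability density $\pi$ supported in $[-1/N,1/N]$, and set $\chi=\sum_{j=1}^N(-1)^{j+1}\binom Nj\pi_j$. Then $\int\chi=1$, and

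$$\phi-\phi*\chi_a=(-1)^N\int\pi(y)\,\Delta^N_{-ay}\phi\,dy$$

has norm at most $Aa^\gamma$. The functions $\phi^a=\phi*\chi_a*\chi_a$ tend to $\phi$ as $a\to0$. Also,

$$(\phi^a-\phi^{a/2})'=(\chi_a+\chi_{a/2})'*(\phi*\chi_a-\phi*\chi_{a/2})$$

has norm at most $CAa^{\gamma-1}$. Since $\int\chi'=0$, we have $\|(\phi^a)'\|_\infty\le Ca^{-1}\sup_{|x|\le a}\|\Delta_x\phi\|_\infty$. Summing over the scales $2^{-j}a$ proves the claim. $\square$

### 2.2. Fractional Lévy processes

Let $L$ be an $\mathbb R^d$-valued Lévy process with respect to a filtration $\mathbb F=(\mathcal F_t)$. Denote its Gaussian covariance by $Q$ and its Lévy measure by $\nu$. Its symbol is defined by $\mathbb Ee^{i\xi\cdot L_t}=e^{-t\Psi(\xi)}$, so that

$$\operatorname{Re}\Psi(\xi)=\tfrac12\,\xi\cdot Q\xi+\int(1-\cos\xi\cdot z)\,\nu(dz).$$

We always assume

$$\liminf_{|\xi|\to\infty}|\xi|^{-\alpha}\operatorname{Re}\Psi(\xi)>0. \tag{2.3}$$

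For Hölder drifts with $\beta>0$, and only for those, we also assume

$$\limsup_{|\xi|\to\infty}|\xi|^{-\alpha}\operatorname{Re}\Psi(\xi)<\infty. \tag{2.4}$$

Both conditions hold for Brownian motion, for every nondegenerate $\alpha$-stable process, and for its tempered or truncated versions. They also hold for atomic Lévy measures such as $\sum_{j\ge1}2^{\alpha j}\delta_{2^{-j}}$ on $\mathbb R$, with $\alpha<2$.

The contribution of the time interval $(s,t]$ to the whole path of the noise is

$$Z^{s,t}_v=\int_{(s,t]}k(v-u)\,dL_u=\int_{[0,v-s]}\big(L_{(v-w)\wedge t}-L_s\big)\,dk(w),\qquad v\in[0,1]. \tag{2.5}$$

The path $Z^{s,t}$ is càdlàg, vanishes on $[0,s]$, is $\mathcal F_t$-measurable, and is independent of $\mathcal F_s$. Moreover, $Z^{s,t}+Z^{t,u}=Z^{s,u}$ and $Z=Z^{0,1}$.

Given $r\in(0,1]$, choose either $\rho=1$ or, if (2.4) holds, $\rho=r^{1/\alpha}$. Split $L=\tilde L+\bar L$ into independent Lévy processes, where $\tilde L$ consists of the Brownian part and the compensated jumps of size at most $\rho$. Write $Z^{s,t}=\tilde Z^{s,t}+\bar Z^{s,t}$ accordingly, and let $\tilde\Psi$ be the symbol of $\tilde L$. Then, uniformly in $r$,

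$$\mathbb E\sup_{u\le r}|\tilde L_u|^2\le C\rho^2,\qquad \operatorname{Re}\tilde\Psi(\xi)\ge c|\xi|^\alpha-C/r. \tag{2.6}$$

Both bounds follow from (2.3), Doob's inequality and

$$\rho^{-2}\operatorname{tr}Q+\int\big(1\wedge\rho^{-2}|z|^2\big)\,\nu(dz)\le C/r.$$

The last inequality is trivial for $\rho=1$. For $\rho=r^{1/\alpha}$, it follows by averaging $\operatorname{Re}\Psi(\xi)\le C(1+|\xi|^\alpha)$ over a centred Gaussian $\xi$ with covariance $\rho^{-2}I$.

**Lemma 2.3.** *Let $Y=\int_0^1f\,d\tilde L$, where $f$ is deterministic with values in $\mathbb R^{d'\times d}$ and $|f|\le C_0$. Suppose that $|\mathbb Ee^{i\xi\cdot Y}|\le C_0\exp(-|a\xi|^\alpha/C_0)$ for some $a\in(0,1]$. Then $Y$ has a smooth density $g$, and*

$$\|\nabla^Ng\|_{L^1}\le C_N\,a^{-N-2d'-1},$$

*where $C_N$ does not depend on $f$, $a$ or $\rho$.*

**Proof.** The jumps of $\tilde L$ are bounded by one, so $|\nabla^j\tilde\Psi(\xi)|\le C_j(1+|\xi|)$ for $j\ge1$. The characteristic function $\hat g(\xi)=\exp(-\int\tilde\Psi(f^{\mathsf T}\xi)\,du)$ therefore satisfies $|\nabla^j\hat g|\le C_j(1+|\xi|)^j|\hat g|$. By Fourier inversion,

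$$(1+|y|)^{d'+1}|\nabla^Ng(y)|\le C\int(1+|\xi|)^{N+d'+1}e^{-|a\xi|^\alpha/C_0}\,d\xi\le Ca^{-N-2d'-1}.\qquad\square$$

**Lemma 2.4.** *Let $P_{s,t}f(x)=\mathbb Ef(x+Z^{s,t}_t)$ and $\bar H>H$. For $j\in\{0,1\}$, $p\in[1,\infty)$ and $\beta<0$,*

$$\|\nabla^jP_{s,t}f\|_\infty\le C(t-s)^{-\bar H(j+d/p)}\|f\|_{L^p},\qquad \|\nabla^jP_{s,t}f\|_\infty\le C(t-s)^{\bar H(\beta-j)}\|f\|_{\mathcal C^\beta}.$$

**Proof.** Take $r=\rho=1$. By (2.6), Lemma 2.3 applies to $\tilde Z_t^{s,t}$ with $a=(t-s)^H$. Its bounds pass by convolution to the density $g$ of $Z^{s,t}_t$.

Put $\bar a=(t-s)^{\bar H}$. The Landau–Kolmogorov inequality gives $\|\nabla^ig\|_{L^1}\le C\|\nabla^Ng\|_{L^1}^{i/N}$. Taking $N$ large, we get $\|\nabla^ig\|_{L^1}\le C_i\bar a^{-i}$ for all $i$. Since $\|\nabla^jg\|_\infty\le C\|\nabla^{j+d}g\|_{L^1}$, it follows that $\|\nabla^jg\|_{L^{p'}}\le C\bar a^{-j-d/p}$. This proves the first bound.

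For the Littlewood–Paley blocks $f_i$ of $f$, Bernstein's inequalities give

$$\|\nabla^jP_{s,t}f_i\|_\infty\le C2^{i(j-\beta)}\min\big(1,(2^i\bar a)^{-N}\big)\|f\|_{\mathcal C^\beta}.$$

Summing over $i$ with $N>j-\beta$ proves the second bound. $\square$

## 3. The problem

We consider the slightly more general equation

$$X_t=\zeta_t+\int_0^tb(s,X_s)\,ds+Z_t,\qquad t\in[0,1], \tag{3.1}$$

where $\zeta$ is an $\mathcal F_0$-measurable random càdlàg path with a prescribed law. The following assumption is in force through Section 7.

**Assumption 3.1.** Condition (2.3) holds, together with one of the following.

(i) The function $b$ is Borel. For some $\beta\in[0,1)$, $q\in(1,\infty]$ and $\ell\in L^q([0,1])$ with $1/q+H(1-\beta)<1$,

$$|b(t,0)|\le\ell(t),\qquad|b(t,x)-b(t,y)|\le\ell(t)\big(|x-y|^\beta+|x-y|\big). \tag{3.2}$$

If $\beta>0$, condition (2.4) also holds.

(ii) $b\in L^q([0,1];L^p(\mathbb R^d))$, where $p\in[1,\infty)$ and $1/q+H(1+d/p)<1$.

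(iii) $b\in L^\infty([0,1];\mathcal C^\beta)$, where $\frac12-\frac1{2H}<\beta<0$.

Case (i) with $\beta=0$ includes the sum of a bounded Borel drift and a Lipschitz one. Let $b_n$ be the convolution of $b$ in $x$ with a standard mollifier supported in $\{|x|\le1/n\}$, and put $\mu=(1+H)/2$.

**Definition 3.1.** A *weak solution* consists of a filtered probability space carrying $L$ and $\zeta$ as above, and a process $X=\zeta+Z+\varphi$ with $\varphi$ continuous and adapted, such that:

- in cases (i) and (ii), $\varphi_t=\int_0^tb(s,X_s)\,ds$, the integral converging absolutely a.s.;
- in case (iii), $\int_0^tb_n(s,X_s)\,ds\to\varphi_t$ in probability for each $t$, and $\sup_{s<t}(t-s)^{-\mu}\|\varphi_t-\varphi_s\|_2<\infty$.

**Definition 3.2.** A weak solution is *strong* if it is adapted to the augmented natural filtration of $\zeta+Z$.

**Remark 3.1.** The path $\zeta$ may contain any perturbation independent of $L$, as well as the memory of negative times. The Mandelbrot–Van Ness formula writes an fBM $B^H$ with $H\in(1/2,1)$ as $Z$ plus a path determined by the past. The same holds for linear fractional stable motion with $H\in(1/\alpha,1)$. In particular, (3.1) contains the equation of [2] for $H>1/2$, whose noise is $B^H-J$ with $J$ an independent jump process.

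The representation of $B^H$ does not matter. Under the usual definitions, $X|_{[0,t]}$ and $B^H$ are conditionally independent given $J$ and $B^H|_{[0,t]}$. Adjoin a two-sided Brownian motion $W$ that generates $B^H$ and is conditionally independent of $(X,J)$ given $B^H$. The conditional law of $X|_{[0,t]}$ given $(W,J)$ then depends only on $J$ and $W|_{(-\infty,t]}$. Hence the increments of $W$ after $t$ are independent of $(J,W|_{(-\infty,t]},X|_{[0,t]})$, as Definition 3.1 requires.

We now fix the parameters. All inequalities in Assumption 3.1 are strict. In cases (i) and (ii) we may therefore take $q<\infty$, and in case (ii) we set $\beta=-d/p$. In case (iii) we set $q=2$ and lower $\beta$ slightly, so that $b_n\to b$ in $L^\infty\mathcal C^\beta$.

Choose $\bar H>H$ and $\varepsilon\in(0,1)$ such that, in cases (i) and (ii),

$$1/q'-\bar H(1-\beta)\ge\varepsilon, \tag{3.3}$$

and, in case (iii),

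$$H+\varepsilon\le\mu\le1+\beta\bar H,\qquad \tfrac12+(\beta-\tfrac12)\bar H\ge\varepsilon,\qquad\mu+(\beta-1)\bar H\ge\varepsilon. \tag{3.4}$$

Note that $H+\varepsilon\le1$ whenever $\beta\le0$.

The drifts $b_n$ satisfy Assumption 3.1 uniformly in $n$, and $|b_n(t,0)|+\operatorname{Lip}b_n(t,\cdot)$ belongs to $L^q([0,1])$. For $\theta\in\mathcal X:=L^{q'}([0,1];\mathbb R^d)$, let $\varphi^{s,t}(\theta)$ be the unique solution of

$$\varphi_v=\int_0^v\mathbf 1_{[s,t]}(u)\,b_n(u,\theta_u+\varphi_u)\,du,$$

and put $S_{s,t}\theta=\theta+\varphi^{s,t}(\theta)$. We suppress $n$ in this notation. By Gronwall's inequality, $S_{s,t}$ is Lipschitz on $\mathcal X$, with a constant depending on $n$. Furthermore,

$$S_{t,u}\circ S_{s,t}=S_{s,u},\qquad S_{s,t}(\theta+h)=S_{s,t}\theta+h\quad\text{if }h=0\text{ a.e. on }[s,t]. \tag{3.5}$$

The solution of (3.1) with drift $b_n$ is $X^n=\zeta+Z+\varphi^n$, where $\varphi^n=\varphi^{0,1}(\zeta+Z)$. From now on, constants $C$ do not depend on $n$.

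## 4. Existence of a weak solution

The estimates in this section adapt known arguments for fBM. Lemma 4.1 follows an idea of [3], and Lemma 4.2 follows [5, 10].

Call $\Phi$ a *forcing after $s$* if $\Phi-Z^{s,1}$ is an $\mathcal F_s$-measurable element of $\mathcal X$. Such a $\Phi$ is also a forcing after every $u\ge s$, and $\zeta+Z$ is a forcing after $0$. For $s\le u<v$ and $\mathcal F_u$-measurable $y$,

$$\mathbb E_uf(\Phi_v+y)=P_{u,v}f(\Phi_v-Z^{u,v}_v+y). \tag{4.1}$$

**Lemma 4.1** (Krylov estimate). *Let $p<\infty$ and $\delta:=1/q'-\bar H(1+d/p)>0$. Let $\Phi$ be a forcing after $s$. Let $\varphi$ be continuous and adapted, with integrable total variation $V$ on $[s,t]$. Then, for every Borel $f\ge0$,*

$$\mathbb E_s\int_s^tf(v,\Phi_v+\varphi_v)\,dv\le C\|f\|_{L^qL^p}(t-s)^\delta\big((t-s)^{\bar H}+\mathbb E_sV\big). \tag{4.2}$$

**Proof.** First let $f$ be continuous with compact support. Fix $v$ and put $v_i=v-2^{-i}(v-s)$. Then

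$$f(v,\Phi_v+\varphi_v)=f(v,\Phi_v+\varphi_s)+\sum_{i\ge0}\big[f(v,\Phi_v+\varphi_{v_{i+1}})-f(v,\Phi_v+\varphi_{v_i})\big].$$

Condition the $i$th bracket on $\mathcal F_{v_{i+1}}$. By (4.1) and Lemma 2.4,

$$\mathbb E_sf(v,\Phi_v+\varphi_v)\le C\|f(v,\cdot)\|_{L^p}\Big((v-s)^{-\bar Hd/p}+\mathbb E_s\int_s^v(v-u)^{-\bar H(1+d/p)}\,|d\varphi_u|\Big).$$

Integration in $v$ and Hölder's inequality give (4.2).

For each event in $\mathcal F_s$, this bounds the expected occupation measure on that event as a functional on $L^qL^p$. Since $p,q<\infty$, the bound extends to Borel $f$. $\square$

Here is a consequence in case (ii). Let $\varphi$ be adapted and absolutely continuous, and let $g$ be $b$ or $b_n$. Stop $\varphi$ when its variation after time $s$ reaches $R$, and apply (4.2) with $f=|g|$. For small $t-s$, the term $\mathbb E_s(V\wedge R)$ can be absorbed. Letting $R\to\infty$ and summing over short intervals, we obtain

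$$\mathbb E_s\int_s^t|\dot\varphi_v|\,dv\le C(t-s)^{H+\varepsilon}+2\,\mathbb E_s\int_s^t|\dot\varphi_v-g(v,\Phi_v+\varphi_v)|\,dv. \tag{4.3}$$

In case (iii), write $\|f\|=\|f\|_{L^\infty\mathcal C^\beta}$ and $[\varphi]=\sup_{s\le u<v\le t}(v-u)^{-\mu}\|\varphi_v-\varphi_u\|_2$.

**Lemma 4.2.** *Assume case (iii). Let $\Phi$ be a forcing after $s$, let $\varphi,\hat\varphi$ be continuous and adapted, and let $f$ be bounded and uniformly Lipschitz in $x$. Put $\tau=t-s$ and $D=\sup_{v\in[s,t]}\|\varphi_v-\hat\varphi_v\|_2$. Then*

$$\Big\|\int_s^tf(v,\Phi_v+\varphi_v)\,dv\Big\|_2\le C\|f\|\big(\tau^\mu+[\varphi]\tau^{1+\varepsilon}\big), \tag{4.4}$$

$$\Big\|\int_s^t\big(f(v,\Phi_v+\varphi_v)-f(v,\Phi_v+\hat\varphi_v)\big)dv\Big\|_2\le C\|f\|\big(\tau^{1/2+\varepsilon}D^{1/2}+([\varphi]+[\hat\varphi])\tau^{1+\varepsilon}\big). \tag{4.5}$$

**Proof.** We use the stochastic sewing lemma [18] in the following form. Suppose that $A_{u,w}$ is $\mathcal F_w$-measurable and that, for $s\le u\le u'\le w\le t$,

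$$\|A_{u,w}\|_2\le K_1(w-u)^{a_1},\qquad\|\mathbb E_u(A_{u,w}-A_{u,u'}-A_{u',w})\|_2\le K_2(w-u)^{a_2},$$

where $a_1>1/2$ and $a_2>1$. Then the dyadic Riemann sums of $A$ over $[s,t]$ have $L^2$ norm at most $C(K_1\tau^{a_1}+K_2\tau^{a_2})$.

Take $A_{u,w}=\mathbb E_u\int_u^wf(v,\Phi_v+\varphi_u)\,dv$. Lemma 2.4 gives $|A_{u,w}|\le C\|f\|(w-u)^{1+\beta\bar H}$. Next,

$$\mathbb E_u(A_{u,w}-A_{u,u'}-A_{u',w})=\mathbb E_u\int_{u'}^w\mathbb E_{u'}\big[f(v,\Phi_v+\varphi_u)-f(v,\Phi_v+\varphi_{u'})\big]dv,$$

which has $L^2$ norm at most $C\|f\|[\varphi](w-u)^{1+(\beta-1)\bar H+\mu}$.

The Riemann sums converge in $L^2$ to the integral in (4.4). Indeed, $\varphi$ is continuous, and removing the conditional expectations adds martingale differences bounded by $2\|f\|_\infty(w-u)$. Thus (4.4) follows from (3.4).

For (4.5), use the difference of the germs for $\varphi$ and $\hat\varphi$. Interpolating between $j=0$ and $j=1$ in Lemma 2.4 bounds this difference by $C\|f\|(w-u)^{1+(\beta-1/2)\bar H}|\varphi_u-\hat\varphi_u|^{1/2}$. The second hypothesis has already been checked for each germ. $\square$

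Applying (4.4) with $f=b_n$ and absorbing the last term on short intervals gives, in case (iii),

$$[\varphi^{s,1}(\Phi)]\le C\quad\text{on }[s,1],\text{ for every forcing }\Phi\text{ after }s. \tag{4.6}$$

In cases (i) and (ii) we need one more fact. Let $Y=\zeta+Z+\varphi$, with $\varphi$ continuous, adapted and of finite variation $V$ on $[0,1]$. For each $R$,

$$\mathbb E\Big[\mathbf 1_{\{V\le R,\ \sup|Y|\le R\}}\int_0^1|b-b_n|(v,Y_v)\,dv\Big]\to0,\quad\text{uniformly in }Y. \tag{4.7}$$

This is clear if $\beta>0$. Otherwise, apply Lemma 4.1 to the stopped process and to $f=|b-b_n|\mathbf 1_{\{|x|\le R\}}$, taking $p$ large when $\beta=0$. Moreover,

$$\mathbb E\int_0^1|b-b_n|(v,Y_v)\,dv\to0. \tag{4.8}$$

In case (i) this follows from (4.7) and $|b-b_n|\le2\ell$. In case (ii) it follows from Lemma 4.1, provided that $\mathbb EV<\infty$.

**Theorem 4.1.** *Under Assumption 3.1, equation (3.1) has a weak solution for every law of $\zeta$.*

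**Proof.** We first show that $(\varphi^n)$ is tight in $C([0,1])$. In case (i), Gronwall's inequality gives $|\dot\varphi^n_t|\le C\ell(t)(1+\sup|\zeta+Z|)$. In case (ii), (4.3) gives

$$\mathbb E\Big(\int_s^t|\dot\varphi^n|\Big)^2=2\,\mathbb E\int_s^t|\dot\varphi^n_v|\,\Big(\mathbb E_v\int_v^t|\dot\varphi^n|\Big)dv\le C(t-s)^{2(H+\varepsilon)},$$

so Kolmogorov's criterion applies. In case (iii) it applies by (4.6). In the first two cases the total variations are tight as well.

By Skorokhod's representation, along a subsequence, copies of $(\zeta,L,\varphi^n)$ converge a.s. to a limit $(\zeta,L,\varphi)$. Since $L$ has no fixed discontinuities, its increments after $t$ remain independent of $(\zeta,L|_{[0,t]},\varphi|_{[0,t]})$. Hence $L$ is a Lévy process for the augmented filtration generated by these variables.

By (2.5), $X^n\to X:=\zeta+Z+\varphi$ boundedly and a.e. in time. Thus, for fixed $j$, $\int_0^tb_j(v,X^n_v)\,dv\to\int_0^tb_j(v,X_v)\,dv$. On the other hand,

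$$\varphi^n_t-\int_0^tb_j(v,X_v^n)\,dv\to0\quad\text{in probability as }n,j\to\infty.$$

This follows from (4.7) in cases (i) and (ii), and from (4.4) and (4.6) in case (iii). Consequently $\int_0^tb_j(v,X_v)\,dv\to\varphi_t$ in probability.

In cases (i) and (ii), (4.7) applied to $X$ identifies the limit as $\int_0^tb(v,X_v)\,dv$. In case (iii), $[\varphi]<\infty$ by Fatou's lemma. $\square$

## 5. A gradient estimate

Fix $n$ and a bounded function $F$ on $L^1([0,1];\mathbb R^d)$ with Lipschitz constant at most one. The constants below depend on neither $n$ nor $F$. Define

$$U_s(\theta)=\mathbb EF\big(S_{s,1}(\theta+Z^{s,1})\big),\qquad\theta\in\mathcal X.$$

Then $U_1=F$. By (3.5) and independence, for $s\le t$,

$$U_s(\theta)=\mathbb EU_t\big(S_{s,t}(\theta+Z^{s,t})\big). \tag{5.1}$$

The Lipschitz constant of $U_s$ in the direction $h$ is

$$\mathcal L_s(h)=\sup_{\theta\in\mathcal X,\ y\ne0}\frac{|U_s(\theta+yh)-U_s(\theta)|}{|y|}.$$

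For fixed $n$, this is a continuous seminorm on $\mathcal X$. By (3.5) and (5.1), it has two properties:

- if $h=0$ a.e. on $[s,t]$, then $\mathcal L_s(h)\le\mathcal L_t(h)$;
- if $h=0$ a.e. on $[t,1]$, then $\mathcal L_t(h)\le\|h\|_{L^1}$.

Below, $e$ denotes an arbitrary unit vector. Put

$$\lambda(s)=1+\sup\big\{\mathcal L_u(\mathbf 1_{[u,1]}e):u\in[s,1],\ |e|=1\big\},$$

and $\lambda(s)=1$ for $s\ge1$. The function $\lambda$ is finite and nonincreasing. Our aim is to bound it uniformly in $n$.

If $h$ is absolutely continuous on $[t,1]$, then $h=h\mathbf 1_{[0,t)}+h_t\mathbf 1_{[t,1]}+\int_t^1\dot h_u\mathbf 1_{[u,1]}\,du$. Hence

$$\mathcal L_t(h)\le\int_0^t|h|+\lambda(t)|h_t|+\int_t^1\lambda|\dot h|\le\lambda(t)|h|_t,\qquad |h|_t:=\int_0^t|h|+|h_t|+\int_t^1|\dot h|. \tag{5.2}$$

For $t=1$, only the first integral is kept.

The next lemma is the only place in this section where Assumption 3.1 on the drift enters quantitatively. Given $r$, we split $L$ with $\rho=r^{1/\alpha}$ if $\beta>0$, and with $\rho=1$ otherwise.

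**Lemma 5.1.** *There is $r_0>0$ with the following property. Let $r\le r_0$, $t=(s+r)\wedge1$ and $\theta\in\mathcal X$. There is a random path $\bar\varphi$, a function of $\theta$ and $\bar L$ alone, such that*

$$\big|U_s(\theta+h)-\mathbb EU_t(\theta+h+Z^{s,t}+\bar\varphi)\big|\le C_A\lambda(s)\,r^{H+\varepsilon} \tag{5.3}$$

*for all $h\in\mathcal X$ with $\sup_{[s,t]}|h|\le Ar^H$. Moreover, for $u\in[s,t]$,*

$$\mathbb E\int_s^t|\tilde Z_v^{s,u}|\,dv\le Cr^{H+\varepsilon}. \tag{5.4}$$

**Proof.** By (2.5) and (2.6), $\mathbb E\sup_{[s,t]}|\tilde Z^{s,u}|\le Cr^\kappa\rho$. The left side of (5.4) is therefore at most $Cr^{1+H}$ if $\beta>0$, and at most $Cr\le Cr^{H+\varepsilon}$ otherwise.

Let $\varphi=\varphi^{s,t}(\theta+h+Z^{s,t})$. By (5.1) and (5.2), it suffices to find $\bar\varphi$, constant after $t$, with $\mathbb E|\varphi-\bar\varphi|_t\le C_Ar^{H+\varepsilon}$. In cases (ii) and (iii), $\bar\varphi=0$ works by (4.3) and (4.6).

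In case (i), take $\bar\varphi=\varphi^{s,t}(\theta+\bar Z^{s,t})$. Put $a=r^H$ if $\beta>0$ and $a=1$ if $\beta=0$, and let

$$G=a+\sup_{[s,t]}|h+\tilde Z^{s,t}|,\qquad D=\sup|\varphi-\bar\varphi|.$$

Then $G\ge a$ and $\mathbb EG\le C_Aa$. By (3.2),

$$D\le\|\ell\|_{L^q}\,r^{1/q'}\big((G+D)^\beta+G+D\big)\le Cr^{1/q'}a^{\beta-1}(G+D).$$

By (3.3), $r^{1/q'}a^{\beta-1}\le r^\varepsilon$. For small $r_0$ we can thus absorb $D$, which gives $\mathbb ED\le C_Ar^{1/q'}a^\beta\le C_Ar^{H+\varepsilon}$. $\square$

Define $\eta\in(0,1/2)$ and $\gamma>1$ by

$$(1-2\eta)(H+\varepsilon)=H+\varepsilon/2,\qquad\gamma=\alpha(H+\varepsilon/2)=1+\alpha(\kappa+\varepsilon/2).$$

Then fix integers $m$ and $N$ such that

$$m>\kappa+1,\qquad m\eta\ge H+2,\qquad N\eta\ge\gamma+2md. \tag{5.5}$$

We first prove regularity of order $\gamma$ in the directions in which the noise acts.

**Lemma 5.2.** *For $s'\ge s$ and $\theta\in\mathcal X$, the function $f(y)=U_s(\theta+yk_{s'}e)$ satisfies*

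$$\|\Delta_x^Nf\|_\infty\le C\lambda(s)|x|^\gamma,\qquad x\in\mathbb R.$$

**Proof.** We may assume $s'<1$. Since $k_{s'}$ vanishes before $s'$, (3.5) and (5.1) reduce the claim to $s'=s$. As $\theta$ is arbitrary, it suffices to bound $\Delta^N_xf(0)$. By (5.2), $\operatorname{Lip}f\le\lambda(s)$, so we may also assume that $|x|$ is small.

We use three time scales:

$$\tau=|x|^\alpha,\qquad\sigma=\tau^{1-\eta},\qquad r=\tau^{1-2\eta}.$$

For small $|x|$ we have $2\sigma\le r\le r_0$. By the choice of $\eta$ and $m$,

$$r^{H+\varepsilon}=|x|^\gamma,\qquad\sigma^mr^{-m-1}\le\tau^{m\eta-1}\le|x|^\gamma. \tag{5.6}$$

Put $t=(s+r)\wedge1$. We write $\approx$ for equality up to $C\lambda(s)|x|^\gamma$, uniformly in $|y|\le N|x|$.

*Step 1: freezing the drift.* For such $y$ we have $\sup_{[s,t]}|yk_s|\le Nr^H$. Lemma 5.1 gives

$$f(y)\approx\mathbb EU_t(\theta+yk_se+Z^{s,t}+\bar\varphi), \tag{5.7}$$

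where $\bar\varphi$ does not depend on $y$. If $t=1$, deleting $yk_se$ costs at most $Nr^{1+H}$, and the claim follows. Assume from now on that $t=s+r<1$.

*Step 2: reduction to finitely many variables.* Define

$$M_j=\int_s^{s+\sigma}\Big(\frac{u-s}\sigma\Big)^jd\tilde L_u\quad(0\le j<m),\qquad \Xi=\theta+\bar Z^{s,t}+\tilde Z^{s+\sigma,t}+\bar\varphi.$$

The vector $M=(M_j)\in\mathbb R^{md}$ is independent of $\Xi$. The argument of $U_t$ in (5.7) equals $\Xi+yk_se+\tilde Z^{s,s+\sigma}$.

For $v\ge t$, expand $k(v-u)$ at $u=s$ to obtain

$$\tilde Z_v^{s,s+\sigma}=\sum_{j<m}a_j(v)M_j+\mathcal R_v,\qquad a_j(v)=\frac{(-\sigma)^j}{j!}k^{(j)}(v-s).$$

For $u\le s+\sigma$ we have $v-u\ge r/2$. The Taylor remainder and its $v$-derivative are therefore bounded by $C\sigma^mr^{-m-1}$. By the Itô isometry and (5.6), $\mathbb E|\mathcal R\mathbf 1_{[t,1]}|_t\le C|x|^\gamma$.

By (5.4), the restriction of $yk_se+\tilde Z^{s,s+\sigma}$ to $[0,t)$ has expected $L^1$ norm at most $C|x|^\gamma$. Using (5.2), we delete both this restriction and $\mathcal R\mathbf 1_{[t,1]}$. Since $a_0=k_s$, this yields

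$$f(y)\approx g(y):=\mathbb E\,G(M_0+ye,M_1,\dots,M_{m-1}),\qquad G(z)=\mathbb EU_t\Big(\Xi+\mathbf 1_{[t,1]}\sum_{j<m}a_jz_j\Big).$$

The function $G$ is bounded. Since $|k_s\mathbf 1_{[t,1]}|_t\le1$, it is $\lambda(s)$-Lipschitz in $z_0$.

*Step 3: smoothing.* By homogeneity and compactness, $\int_0^1|\sum_j\xi_jw^j|^\alpha dw\ge c|\xi|^\alpha$ on $\mathbb R^{md}$. Hence (2.6) gives

$$|\mathbb Ee^{i\xi\cdot M}|=\exp\Big(-\sigma\int_0^1\operatorname{Re}\tilde\Psi\Big(\sum_j\xi_jw^j\Big)dw\Big)\le Ce^{-c\sigma|\xi|^\alpha}.$$

Thus Lemma 2.3 applies to $M$, with $d'=md$ and $a=\sigma^{1/\alpha}=|x|^{1-\eta}$. Put one derivative on $G$ and $N-1$ derivatives on the density of $M$. This gives $\|g^{(N)}\|_\infty\le C\lambda(s)a^{-N-2md}$. By (5.5),

$$|\Delta^N_xg(0)|\le C\lambda(s)|x|^{N\eta-2md}\le C\lambda(s)|x|^\gamma.$$

Since $f\approx g$ at the points $0,x,\dots,Nx$, the lemma follows. $\square$

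We next use the cancellation in the direction $\psi_{s,\tau}$ defined in (2.1).

**Lemma 5.3.** *There is $\tau_1>0$ such that*

$$\mathcal L_s(\psi_{s,\tau}e)\le C\lambda(s)\,\tau^{\kappa+\varepsilon/2},\qquad0<\tau\le\tau_1.$$

**Proof.** Let $\phi(y)=U_s(\theta+y\psi_{s,\tau}e)$. Given $x$, let $T_j$ be translation by $x(-1)^j\binom mjk_{s+j\tau}e$, acting on functions on $\mathcal X$. By Lemma 5.2, $\|(T_j-1)^NU_s\|_\infty\le C\lambda(s)|x|^\gamma$. The $T_j$ commute, and

$$T_0\cdots T_m-1=\sum_{j=0}^mT_0\cdots T_{j-1}(T_j-1).$$

Each term in the $(m+1)N$th power of this sum contains a factor $(T_j-1)^N$ for some $j$. Therefore

$$\|\Delta_x^{(m+1)N}\phi\|_\infty\le C\lambda(s)|x|^\gamma,\qquad x\in\mathbb R. \tag{5.8}$$

Now let $|x|\le\tau^{1/\alpha}$, $r=\tau^{1-2\eta}$ and $t=(s+r)\wedge1$. For small $\tau$ we have $2m\tau\le r\le r_0$. By (2.2), $\sup_{[s,t]}|x\psi_{s,\tau}|\le2^mr^H$ and

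$$|x\psi_{s,\tau}|_t\le Cr^{1+H}+C\tau^mr^{-m-1}\le C\tau^{H+\varepsilon/2}.$$

Apply (5.3) with $h=0$ and with $h=x\psi_{s,\tau}e$, and compare the two expectations by (5.2). Since the base point is arbitrary,

$$\|\Delta_x\phi\|_\infty\le C\lambda(s)\,\tau^{H+\varepsilon/2},\qquad|x|\le\tau^{1/\alpha}. \tag{5.9}$$

By (5.8), (5.9) and Lemma 2.2 with $a=\tau^{1/\alpha}$, we get $\operatorname{Lip}\phi\le C\lambda(s)\tau^{H+\varepsilon/2-1/\alpha}$. This is the claim. $\square$

**Theorem 5.1.** *There is a constant $C$, independent of $n$ and $F$, such that $\lambda(0)\le C$.*

**Proof.** We show that, for some $l>0$ independent of $n$ and $F$,

$$\mathcal L_s(\mathbf 1_{[s,1]}e)\le\tfrac12\lambda(s)+C\lambda(s+l). \tag{5.10}$$

Suppose first that $\kappa>0$. For $s'\ge s$, (5.2) gives $\mathcal L_s(k_{s'}e)\le l^\kappa\lambda(s)+\lambda(s+l)$. Split the integral in Lemma 2.1 at $\tau_0\le\tau_1$. Use Lemma 5.3 below $\tau_0$ and the last inequality above $\tau_0$. Then

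$$\mathcal L_s(\mathbf 1_{[s,1]}e)\le C\tau_0^{\varepsilon/2}\lambda(s)+C\tau_0^{-\kappa}\big(l^\kappa\lambda(s)+\lambda(s+l)\big).$$

Choosing first $\tau_0$ and then $l$ small gives (5.10).

If $\kappa=0$, then $k_s=\mathbf 1_{[s,1]}$. In this case (2.1) and Lemma 5.3 give

$$\mathcal L_s(k_se)\le Cl^{\varepsilon/2}\lambda(s)+2^m\lambda(s+l),$$

and (5.10) again holds for small $l$.

Since $\lambda$ is nonincreasing, (5.10) implies $\lambda(s)\le1+\frac12\lambda(s)+C\lambda(s+l)$. Since $1\le\lambda<\infty$, it follows that $\lambda(s)\le C\lambda(s+l)$. Iterating $\lceil1/l\rceil$ times proves the theorem. $\square$

## 6. Uniqueness in law and pathwise uniqueness

Choose integers $K_n$ and put $t_i=i/K_n$. In cases (i) and (ii), take $K_n$ so large that $\int_{t_i}^{t_{i+1}}\operatorname{Lip}b_n(v,\cdot)\,dv\le\log2$ for all $i$. In case (iii), let $K_n\to\infty$ so slowly that $K_n\|b-b_n\|\to0$.

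Consider $Y=\zeta+Z+\varphi$, where $\varphi$ is continuous and adapted and $\varphi_0=x$ is deterministic. On $[t_i,t_{i+1}]$, let $\varphi^{(i)}$ solve

$$\dot\varphi^{(i)}_v=b_n\big(v,\zeta_v+Z_v+\varphi_v^{(i)}\big),\qquad\varphi^{(i)}_{t_i}=\varphi_{t_i}. \tag{6.1}$$

We measure how far $Y$ is from solving the mollified equation by

$$\mathcal E_n(Y)=\sum_{i<K_n}\ \sup_{v\in[t_i,t_{i+1}]}\mathbb E|\varphi_v-\varphi_v^{(i)}|.$$

**Lemma 6.1.** *For $F$ as in Section 5,*

$$\mathbb E\big|\mathbb E_0F(Y)-\mathbb E_0F(X^n)\big|\le C\big(|x|+\mathcal E_n(Y)\big).$$

**Proof.** The paths $\Theta_i=\zeta+Z^{0,t_i}+\varphi_{\cdot\wedge t_i}$ are $\mathcal F_{t_i}$-measurable, with $\Theta_0=\zeta+x$ and $\Theta_{K_n}=Y$. Put $\hat\Theta_{i+1}=S_{t_i,t_{i+1}}(\Theta_i+Z^{t_i,t_{i+1}})$. By (5.1),

$$U_{t_i}(\Theta_i)=\mathbb E_{t_i}U_{t_{i+1}}(\hat\Theta_{i+1}).$$

The path $\Theta_{i+1}-\hat\Theta_{i+1}$ vanishes before $t_i$, equals $\varphi-\varphi^{(i)}$ on $[t_i,t_{i+1}]$, and is constant afterwards. Telescoping and (5.2) give

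$$\mathbb E\big|\mathbb E_0F(Y)-U_0(\zeta+x)\big|\le2\lambda(0)\,\mathcal E_n(Y).$$

Finally, $|U_0(\zeta+x)-U_0(\zeta)|\le\lambda(0)|x|$ and $U_0(\zeta)=\mathbb E_0F(X^n)$. Theorem 5.1 completes the proof. $\square$

**Lemma 6.2.** *Every weak solution $X$ satisfies $\mathcal E_n(X)\to0$.*

**Proof.** In cases (i) and (ii), Gronwall's inequality gives, for any absolutely continuous $\varphi$,

$$\mathcal E_n(Y)\le2\,\mathbb E\int_0^1|\dot\varphi_v-b_n(v,Y_v)|\,dv. \tag{6.2}$$

For $Y=X$, the right side tends to zero by (4.8). In case (ii), the integrability of the variation needed there follows from (4.3).

In case (iii), constants may also depend on $[\varphi]$. Apply (4.4) to $b_j-b_n$ and let $j\to\infty$. For $v\in[t_i,t_{i+1}]$, Fatou's lemma gives

$$\Big\|\varphi_v-\varphi_{t_i}-\int_{t_i}^vb_n(u,X_u)\,du\Big\|_2\le C\|b-b_n\|.$$

By (4.6), $[\varphi^{(i)}]\le C$. Let $\tau=1/K_n$ and $D=\sup_{v\in[t_i,t_{i+1}]}\|\varphi_v-\varphi_v^{(i)}\|_2$, which is finite. By (4.5),

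$$D\le C\|b-b_n\|+C\tau^{1/2+\varepsilon}D^{1/2}+C\tau^{1+\varepsilon}.$$

Thus $D\le C(\|b-b_n\|+\tau^{1+\varepsilon})$, and $\mathcal E_n(X)\le C(K_n\|b-b_n\|+K_n^{-\varepsilon})\to0$. $\square$

**Theorem 6.1.** *Under Assumption 3.1, the law of $\zeta$ determines the joint law of $(\zeta,X)$ for every weak solution of (3.1).*

**Proof.** By Lemmas 6.1 and 6.2,

$$\mathbb E[g(\zeta)F(X)]=\lim_n\mathbb E[g(\zeta)F(X^n)]$$

for every bounded Borel $g$ and every bounded Lipschitz $F$ on $L^1$. The right side depends only on the laws of $\zeta$ and $L$. Such functions $F$ determine laws on $L^1$, and hence laws of càdlàg paths without a jump at time $1$. $\square$

The same argument shows that laws are as stable as they would be for a Lipschitz drift.

**Theorem 6.2.** *Assume case (i) or (ii), and let $X$ be a weak solution. Let $Y=\zeta+Z+\varphi$, where $\varphi$ is adapted and absolutely continuous with $\varphi_0=x\in\mathbb R^d$. For every bounded $1$-Lipschitz function $F$ on $L^1$,*

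$$|\mathbb EF(Y)-\mathbb EF(X)|\le C\Big(|x|+\mathbb E\int_0^1|\dot\varphi_t-b(t,Y_t)|\,dt\Big).$$

**Proof.** We may assume that the right side is finite. Then (4.8) applies to $Y$, using (4.3) in case (ii). Combine Lemma 6.1 with (6.2) and let $n\to\infty$. $\square$

For pathwise uniqueness we take the maximum of two solutions, as in [2, 21].

**Theorem 6.3.** *Let $d=1$. Two weak solutions on the same filtered space, with the same $\zeta$ and $L$, coincide a.s.*

**Proof.** The scalar equation (6.1) preserves order. Its solution started from the maximum of two points is therefore the maximum of the two solutions. Since $|a\vee a'-c\vee c'|\le|a-c|+|a'-c'|$, two weak solutions satisfy

$$\mathcal E_n(X^1\vee X^2)\le\mathcal E_n(X^1)+\mathcal E_n(X^2)\to0.$$

By Lemma 6.1, $X^1\vee X^2$ has the same law as $X^1$ and as $X^2$. It dominates both, so all three coincide. $\square$

**Remark 6.1.** The restriction to $d=1$ is necessary. For planar fBM with $H\in(1/2,1)$ and $0\le\beta<1-1/(2H)$, Hess-Childs and Rowan [13] construct drifts in $L^\infty_tC^\beta_x$ for which pathwise uniqueness fails. By Theorem 6.1, their equations are nevertheless well posed in law.

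## 7. Existence of strong solutions

**Theorem 7.1.** *Let $d=1$ and let Assumption 3.1 hold. On any filtered space carrying $\zeta$ and $L$, equation (3.1) has a unique strong solution $X$, and $\sup_t|X_t^n-X_t|\to0$ in probability.*

**Proof.** We use Lemma 1.1 of Gyöngy and Krylov [11]. It states that a sequence of random elements of a Polish space converges in probability if every pair of subsequences has a further subsequence converging jointly in law to a limit on the diagonal.

For two subsequences, the laws of $(\zeta,L,\varphi^{n_j},\varphi^{n'_j})$ are tight. By the proof of Theorem 4.1, any limit consists of two weak solutions on one filtered space, with the same $\zeta$ and $L$. They coincide by Theorem 6.3.

Hence $\varphi^n$ converges in probability in $C([0,1])$, and the proof of Theorem 4.1 shows that the limit gives a solution. This solution is strong because each $X^n$ is adapted to $\zeta+Z$. Uniqueness is Theorem 6.3. $\square$

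**Remark 7.1.** By Remark 3.1, the reserve equation of [2],

$$X_t=x+\int_0^t\big(rX_s+c(1+\varrho(s,X_s))\big)\,ds+B^H_t-J_t,$$

has a unique strong solution for every bounded Borel loading $\varrho$, every $H\in(1/2,1)$ and every independent càdlàg claim process $J$. The same is true when $B^H$ is replaced by a linear fractional $\alpha$-stable motion with $1/\alpha<H<1$.

## 8. Non-uniqueness below the threshold

The following example is the classical Peano construction, used for other noises in [7, 10, 23].

**Theorem 8.1.** *Let $d=1$ and $\zeta=0$, and let $L$ be symmetric $\alpha$-stable with $\alpha\in(0,2]$. Suppose that $\beta\in[0,1)$ and $q\in(1,\infty]$ satisfy $1/q+H(1-\beta)>1$. Then there is a drift satisfying (3.2) with $\ell\in L^q$ for which (3.1) has two strong solutions with mutually singular laws.*

**Proof.** Since $y^\beta\le1+y$, we may replace $\beta=0$ by a small positive exponent. Choose $a\in[0,1)$ such that $t^{-a}\in L^q$ and $\omega:=(1-a)/(1-\beta)<H$. Define

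$$b(t,x)=t^{-a}\operatorname{sgn}(x)\,(|x|^\beta\wedge1),\qquad(\mathcal TY)_t=Z_t+\int_0^tb(s,Y_s)\,ds.$$

The map $\mathcal T$ is nonanticipating and preserves order. Its values lie between the paths $Y^\pm_t=Z_t\pm t^{1-a}/(1-a)$. Thus $\mathcal T^jY^+$ decreases and $\mathcal T^jY^-$ increases in $j$. Their limits $X^+$ and $X^-$ are strong solutions.

By scaling and the Borel–Cantelli lemma, $\sup_{s\le t}|L_s|=o(t^\delta)$ a.s. as $t\downarrow0$, for every $\delta<1/\alpha$. By (2.5), it follows that $Z_t=o(t^\omega)$.

Choose $c\in(0,1]$ with $c^\beta\ge2c\,\omega$, and put $y_t=ct^\omega$. Then

$$\int_0^tb(s,y_s)\,ds=\frac{c^\beta}{\omega}t^\omega\ge2y_t.$$

Almost surely, $|Z|\le y$ on some interval $[0,t_0]$ with $t_0>0$. On that interval $y\le\mathcal Ty\le Y^+$, so iteration gives $X^+\ge y$. In the same way, $X^-\le-y$ there. Thus $X^+$ is positive and $X^-$ is negative immediately after time zero, and their laws are mutually singular. $\square$

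**Remark 8.1.** We have not treated equality in the conditions of Assumption 3.1. Nor have we treated $\kappa<0$, where each jump of $L$ makes $Z$ unbounded. Sharpness is claimed only for case (i).
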